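\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newenvironment{remark}{\begin{rem}\rm}{\end{rem}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\crs}{\operatorname{cr}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Flux}{\operatorname{Flux}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\SDiff}{\operatorname{SDiff}}

\title{The flux width of magnetic fields\\ via minimal spheres.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that a volume preserving vector field without zeros on $S^3$ cannot be relaxed: its energy stays above an explicit positive constant under all frozen-in-field deformations. The helicity may vanish, and no invariant domain or closed orbit is needed. The obstruction is a min-max invariant, the flux width, which is defined for every field and bounds the asymptotic crossing number from below. Its positivity comes from an area estimate for minimal spheres in metrics that collapse along the field lines. The theorem extends to all closed oriented 3-manifolds that are not aspherical, and to the solid torus. It fails as soon as one zero is allowed: we construct a smooth field on $S^3$ with a single zero whose energy can be made arbitrarily small.
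\end{abstract}

\section{Introduction}

The aim of this paper is to decide whether a magnetic field without null points on $S^3$ can lose all of its energy in an ideal evolution. Let $B$ be a smooth divergence free vector field on an oriented Riemannian 3-manifold $M$ with volume form $\mu$. In a perfect conductor the closed 2-form $\omega_B=\iota_B\mu$ is carried by the fluid. At any later time the field is therefore $\varphi\cdot B$ for some diffeomorphism $\varphi$, where
\begin{equation}\label{eq:frozen}
 \omega_{\varphi\cdot B}=(\varphi^{-1})^*\omega_B .
\end{equation}
If the motion is incompressible, then $\varphi$ lies in the identity component $\SDiff_0(M)$ of the group of volume preserving diffeomorphisms, and $\varphi\cdot B=\varphi_*B$. We say that $B$ \emph{relaxes} if the energy $E_2(\varphi_*B)=\int_M|\varphi_*B|^2\mu$ has infimum zero over $\SDiff_0(M)$. The question of which fields relax goes back to Sakharov and Zeldovich \cite[Ch.~III]{AK}. The field of a rigid rotation of a ball does \cite{Fr99}. Arnold \cite{Ar} showed that a field with nonzero helicity does not. Freedman \cite{Fr88} and Freedman and He \cite{FH} showed the same for fields modeled on nontrivial knots and links.

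Higher helicities were introduced to detect what the ordinary helicity misses. The third order helicities of Berger \cite{Be}, Laurence and Stredulinsky \cite{LS} and Komendarczyk \cite{Ko} all require invariant domains, and an ergodic field has none. Moreover, helicity is the only invariant of general fields within natural classes of regular functionals \cite{EPT,Ku}. Finding further invariants that bound the energy of a general field is a problem from \cite{AK}, listed as Problem~34 in \cite{KMS}; see \cite[Appendix A]{Me} for a recent account.

We define an invariant $\W(B)\geq0$, the \emph{flux width}, for every $B$ on the unit sphere $S^3$. It is the least unsigned flux needed to pull a 2-sphere over $S^3$, a version for maps of the trunkenness of Dehornoy and Rechtman \cite{DR}. Our main result, Theorem~\ref{th:energy}, is that for every $B$ without zeros and every diffeomorphism $\varphi$,
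\begin{equation}\label{eq:main}
 \boxed{\ \|\varphi\cdot B\|_{L^{3/2}}\ \geq\ \sqrt{\crs(\varphi\cdot B)}\ \geq\ \frac{\W(B)}{104}\ \geq\ 10^{-4}\min_{S^3}\frac{|B|^3}{(|B|+|\nabla B|)^2}\ >0.\ }
\end{equation}
Here $\crs$ is the asymptotic crossing number of Freedman and He, and the first inequality is theirs. Thus \emph{no field without null points on $S^3$ relaxes}, whatever its helicity and its dynamics.

The argument falls into two parts. The first part proves that $\W(B)>0$. We shrink the metric in the direction of $B$, so that area converges to unsigned flux. Although the curvature of these metrics is in general unbounded, Section~\ref{sec:gap} shows that their minimal spheres have area bounded below. In Section~\ref{sec:width} min-max theory turns this into a bound for $\W(B)$.

The second part relates $\W(B)$ to the energy. Section~\ref{sec:crossing} proves the middle inequality of \eqref{eq:main}. Section~\ref{sec:energy} derives the energy bound and extends it to the solid torus and to all closed oriented 3-manifolds that are not aspherical. Section~\ref{sec:relax} shows that the hypotheses cannot be dropped; in particular, a field with exactly one zero can relax. We compare with earlier work in Section~\ref{sec:compare}.

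\section{Minimal spheres and the Poincar\'e--Hopf theorem.}\label{sec:gap}

Let $(M,g)$ be a closed oriented Riemannian 3-manifold and let $n$ be a unit vector field with $\dv n=0$. Put $\lambda=g(n,\cdot)$ and $\omega=\iota_n\vol_g$. Since $M$ is parallelizable, we may fix an orthonormal frame $E_1,E_2,E_3$. Write $E_c=\sum c_iE_i$ for $c\in\R^3$, and choose $\Lambda>0$ with
\begin{equation}\label{eq:Lambda}
 |\nabla n|\leq\Lambda,\qquad |\nabla E_c|\leq\Lambda|c| .
\end{equation}
Throughout the paper $|\nabla X|$ is the operator norm of $v\mapsto\nabla_vX$. We collapse $M$ along $n$ by setting
\[
 g_\delta=g-(1-\delta^2)\,\lambda\otimes\lambda,\qquad 0<\delta\leq1 .
\]

The following classical picture explains our approach. If $\ker\lambda$ is integrable, its leaves are minimal for every $g_\delta$. Any other minimal surface has only saddle tangencies with them, so it is not a sphere. This is the minimal surface form of Novikov's theorem \cite{No}; see Sullivan \cite{Su} and Hass \cite{Ha}. In general minimal spheres do exist. We compare them with a whole family of plane fields near $\ker\lambda$, and count tangencies of positive index as in the Alexandrov--Bakelman--Pucci estimate.

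Recall that a nonconstant harmonic map $u:S^2\to(M,g_\delta)$ is a conformal branched minimal immersion \cite{SU,GOR}. It has finitely many branch points, and in local coordinates at each of them
\begin{equation}\label{eq:branch}
 \partial_\zeta u=\zeta^k\bigl(\Xi+o(1)\bigr),\qquad k\geq1,\quad 0\neq\Xi\in T_{u(0)}M\otimes\mathbb C .
\end{equation}

\begin{theorem}[Area Gap Theorem]\label{th:gap}
For every $\delta\in(0,1]$, every nonconstant harmonic map $u:S^2\to(M,g_\delta)$ satisfies
\[
 \Area_{g_\delta}(u)\geq\frac1{31\Lambda^2}.
\]
\end{theorem}

\begin{proof}
Norms and derivatives of fields on $M$ refer to $g$ unless they are marked with $\delta$. For $c\in\R^3$ put
\[
 V_c=E_c-\lambda(E_c)\,n,\qquad \lambda_c=\lambda+g(V_c,\cdot),\qquad a_c=u^*\lambda_c .
\]
For $|c|\leq1$ we have $|V_c|\leq1$, and $|\nabla V_c|\leq3\Lambda$ by \eqref{eq:Lambda}. The plane $\ker\lambda_c$ is the graph over $\ker\lambda$ of a linear function of norm $|V_c|$. Hence
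\begin{equation}\label{eq:area-plane}
 dA_{g_\delta}=(1+\delta^2|V_c|^2)^{1/2}\,|\omega|\qquad\text{on }\ker\lambda_c .
\end{equation}
Let $\Sigma=\{u^*\omega\neq0\}\subset S^2$, with the metric $u^*g_\delta$. A zero of $a_c$ is either a branch point or a point where the tangent plane of $u$ is $\ker\lambda_c$. In the second case it lies in $\Sigma$.

\medskip\noindent\emph{Step 1: the linearization at a zero.}
Let $|c|\leq1$ and let $x\in\Sigma$ be a zero of $a_c$. Let $A$ be the matrix of the derivative of $a_c$ at $x$ in an orthonormal basis $v_1,v_2$, which we identify with a $g_\delta$-orthonormal basis of $\ker\lambda_c$. We claim that
\begin{equation}\label{eq:det}
 \det A\leq89\Lambda^2 .
\end{equation}
The $g_\delta$-dual of $\lambda_c$ is $X=\delta^{-2}n+V_c$, and $|X|_\delta^2=\delta^{-2}+|V_c|^2$. Since $\vol_{g_\delta}=\delta\vol_g$ and $\dv n=0$, we have $\dv_\delta X=\dv V_c$. The trace of $A$ is the divergence on the surface of the tangential part of $X$. Because $u$ is minimal, this equals the divergence of $X$ along the tangent plane. At $x$ the unit normal is $\nu=X/|X|_\delta$, so
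\[
 \operatorname{tr}A=\dv_\delta X-g_\delta(\nabla^\delta_\nu X,\nu)
 =\dv V_c-\frac{X(|V_c|^2)}{2(\delta^{-2}+|V_c|^2)} .
\]
The first term is at most $9\Lambda$ in absolute value. The second is at most $6\Lambda$, because $|X|\leq2\delta^{-2}$. Thus $|\operatorname{tr}A|\leq15\Lambda$.

By \eqref{eq:area-plane}, applied to $g_\delta$ and to $g_1=g$, we have $|v_1\wedge v_2|\leq\sqrt2$. Therefore
\[
 |A_{12}-A_{21}|=|d\lambda_c(v_1,v_2)|\leq2\,|\nabla(n+V_c)|\,|v_1\wedge v_2|\leq8\sqrt2\,\Lambda .
\]
Every real $2\times2$ matrix satisfies
\[
 4\det A=(\operatorname{tr}A)^2+(A_{12}-A_{21})^2-(A_{11}-A_{22})^2-(A_{12}+A_{21})^2 .
\]
Hence $4\det A\leq(225+128)\Lambda^2$, which gives \eqref{eq:det}.

\medskip\noindent\emph{Step 2: the set of all zeros.}
Let $Z=\{(x,c)\in\Sigma\times\R^3\mid a_c(x)=0\}$. In a local orthonormal frame $v_1,v_2$ on $\Sigma$ we can write $a_c(x)=a_0(x)+L(x)c$, where $L(x)$ is a $2\times3$ matrix. Its entries are $L_{ji}=g(E_i,v_j^\perp)$, where $v_j^\perp$ is the projection of $du(v_j)$ to $\ker\lambda$. So $LL^T$ is the Gram matrix of $v_1^\perp,v_2^\perp$, and
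\[
 J:=\sqrt{\det LL^T}=|u^*\omega(v_1,v_2)|>0 .
\]
Thus $Z$ is a smooth 3-manifold, fibered over $\Sigma$ by affine lines. Parametrize these lines locally as $c(x,s)=c(x,0)+s\,w(x)$, where $w(x)$ is a unit vector spanning $\ker L(x)$. Differentiating $a_{c(x,s)}(x)=0$ in $x$ gives $A+L\,\partial_xc=0$. Also $\partial_sc=w$, and $L$ has determinant $\pm J$ on $w^\perp$. It follows that the projection $Z\to\R^3$ has Jacobian
\begin{equation}\label{eq:jacobian}
 |\det A|/J
\end{equation}
with respect to $dA_{g_\delta}\,ds$. At points of $Z$ with $|c|\leq1$ we have $J\geq1/\sqrt2$, by \eqref{eq:area-plane}.

\medskip\noindent\emph{Step 3: the index count.}
By Sard's theorem and \eqref{eq:jacobian}, for almost every $c$ all zeros of $a_c$ in $\Sigma$ are nondegenerate. Each then has index $\operatorname{sign}\det A$. At a branch point, \eqref{eq:branch} gives
\[
 a_c=2\operatorname{Re}\bigl(\zeta^k(\lambda_c(\Xi)+o(1))\,d\zeta\bigr).
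\]
The affine function $c\mapsto\lambda_c(\Xi)$ is not identically zero, because the forms $\lambda_c$ span the cotangent space. So for almost every $c$ the branch point is an isolated zero of index $-k<0$. The indices add up to $\chi(S^2)=2$. Hence, for almost every $c$, the form $a_c$ has at least two zeros in $\Sigma$ with $\det A>0$.

Now apply the area formula to the projection of
\[
 Z_+=\{(x,c)\in Z\mid |c|<1,\ \det A>0\}
\]
to the unit ball. A line meets this ball in a segment of length at most $2$. Using \eqref{eq:det} we obtain
\[
 2\cdot\frac{4\pi}3\leq\int_{Z_+}\frac{\det A}{J}\,ds\,dA_{g_\delta}\leq2\sqrt2\cdot89\Lambda^2\,\Area_{g_\delta}(u).
\]
The theorem follows, since $3\cdot2\sqrt2\cdot89/8\pi<31$.
\end{proof}

\section{Definition of the flux width.}\label{sec:width}

For a map $u\in C^0\cap W^{1,2}(S^2,M)$ define the \emph{unsigned flux}
\[
 \Flux(B;u)=\int_{S^2}|u^*\omega_B| .
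\]
A \emph{sweepout} of $S^3$ is a continuous path $\sigma:[0,1]\to C^0\cap W^{1,2}(S^2,S^3)$ such that $\sigma_0$ and $\sigma_1$ are constant maps and the induced map $S^3\to S^3$ has nonzero degree.

\begin{definition}
The \emph{flux width} of a divergence free field $B$ on $S^3$ is
\[
 \W(B)=\inf_\sigma\ \max_{t\in[0,1]}\Flux(B;\sigma_t),
\]
where the infimum is taken over all sweepouts.
\end{definition}

A diffeomorphism $\varphi$ permutes the sweepouts, and $\Flux(\varphi\cdot B;\varphi\circ u)=\Flux(B;u)$ by \eqref{eq:frozen}. Hence
\begin{equation}\label{eq:invariance}
 \W(\varphi\cdot B)=\W(B)\qquad\text{for every diffeomorphism }\varphi .
\end{equation}

Suppose that $B$ has no zeros on a closed oriented Riemannian 3-manifold $(M,g_0)$. We bring it into the setting of Section~\ref{sec:gap} by the conformal change
\begin{equation}\label{eq:conformal}
 g=|B|\,g_0,\qquad n=|B|^{-3/2}B .
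\end{equation}
Then $n$ is a $g$-unit field, and $\iota_n\vol_g=\omega_B$ is closed, so $\dv_gn=0$. By Appendix~\ref{apx:A}, we may take
\begin{equation}\label{eq:Lambda-B}
 \Lambda=\frac32\max_M\frac{K_0|B|+|\nabla B|}{|B|^{3/2}},
\end{equation}
with norms and derivatives in $g_0$. The constant $K_0$ depends only on $(M,g_0)$, and $K_0=1$ for the unit sphere. On $S^3$ we thus have $\Lambda^2=9/(4q(B))$, where
\[
 q(B):=\min_{S^3}\frac{|B|^3}{(|B|+|\nabla B|)^2}.
\]

If the $g$-normal of a plane makes the angle $\alpha$ with $n$, then on that plane
\[
 |\omega_B|=|\cos\alpha|\,dA_g,\qquad dA_{g_\delta}=(\cos^2\alpha+\delta^2\sin^2\alpha)^{1/2}dA_g .
\]
Therefore every map $u$ satisfies
\begin{equation}\label{eq:collapse}
 \Area_{g_\delta}(u)\leq\Flux(B;u)+\delta\,\Area_g(u).
\end{equation}

We use the min-max theory of Sacks and Uhlenbeck \cite{SU} in the form proved by Colding and Minicozzi \cite{CM}. They show that the infimum of $\max_t\Area(\sigma_t)$ over a nontrivial homotopy class of sweepouts is positive, and is the sum of the areas of finitely many harmonic spheres. In particular:

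\begin{theorem}[\cite{CM}]\label{th:CM}
For every smooth metric on $S^3$ and every sweepout $\sigma$, there is a nonconstant harmonic map $S^2\to S^3$ of area at most $\max_t\Area(\sigma_t)$.
\end{theorem}

\begin{theorem}[Positivity Theorem]\label{th:positive}
If a divergence free field $B$ on $S^3$ has no zeros, then $\W(B)\geq q(B)/70$.
\end{theorem}

\begin{proof}
Fix a sweepout $\sigma$. Theorem~\ref{th:CM} for the metric $g_\delta$, together with Theorem~\ref{th:gap} and \eqref{eq:collapse}, gives
\[
 \frac1{31\Lambda^2}\leq\max_t\Area_{g_\delta}(\sigma_t)\leq\max_t\Flux(B;\sigma_t)+\delta\max_t\Area_g(\sigma_t).
\]
The last maximum is finite and independent of $\delta$. Letting $\delta\to0$ and taking the infimum over $\sigma$, we get $\W(B)\geq4q(B)/279\geq q(B)/70$.
\end{proof}

\section{The flux width and the asymptotic crossing number.}\label{sec:crossing}

In this section $B$ may have zeros. Let $\hat B$ be the field on Euclidean $\R^3$ whose flux form is the pullback of $\omega_B$ by the inverse stereographic projection. The conformal factor is $\Omega=2/(1+|x|^2)$, and $|\hat B|=\Omega^2|B|$. Hence
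\begin{equation}\label{eq:decay}
 |\hat B(x)|\leq C(1+|x|^2)^{-2},\qquad \|\hat B\|_{L^{3/2}(\R^3)}=\|B\|_{L^{3/2}(S^3)} .
\end{equation}
Following Freedman and He \cite{FH}, put
\[
 \crs(B)=\frac1{4\pi}\int_{\R^3}\int_{\R^3}\frac{|\det(\hat B(x),\hat B(x'),x-x')|}{|x-x'|^3}\,dx\,dx' .
\]
This is the helicity integral with an absolute value inserted. Its ergodic meaning is the average asymptotic number of crossings between two field lines, counted without signs. It is not invariant under frozen-in-field deformations, but it is bounded below by the invariant $\W$.

The idea is that a planar projection of $\hat B$ defines a length on the plane. The length of a curve is the flux through the vertical wall above it, and the total area is controlled by the number of crossings. We then cut the plane into short curves with the following result, which sharpens one of Balacheff and Sabourau \cite{BS}.

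\begin{theorem}[Liokumovich, \cite{Lio}]\label{th:slicing}
For every Riemannian metric $\gamma$ on $S^2$ there is a Morse function $f:S^2\to\R$ all of whose fibers have length at most $52\sqrt{\Area(\gamma)}$.
\end{theorem}

\begin{theorem}[Width--Crossing Inequality]\label{th:crossing}
Every divergence free field $B$ on $S^3$ satisfies $\W(B)\leq104\sqrt{\crs(B)}$.
\end{theorem}

\begin{proof}
\emph{Step 1: the projection.} For a unit vector $\theta$ let
\[
 I(\theta)=\int_{\R^3}\int_\R|\det(\hat B(x),\hat B(x+s\theta),\theta)|\,ds\,dx .
\]
Integration in polar coordinates centered at $x$ shows that the mean of $I$ over the unit sphere is $2\crs(B)$. A rotation of $\R^3$ changes neither $\W$ nor $\crs$, so we may assume that $I(\theta)\leq2\crs(B)$ for the vertical direction $\theta$.

Write $x=(y,z)\in\R^2\times\R$ and $\hat B=(p,\hat B_3)$, and denote the determinant of two vectors in $\R^2$ by $\times$. Put
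\[
 \kappa(y)=\iint|p(y,z)\times p(y,z')|\,dz\,dz',\qquad F_y(v)=\int|p(y,z)\times v|\,dz .
\]
Then $\int\kappa\,dy=I(\theta)\leq2\crs(B)$. By \eqref{eq:decay}, $F_y(v)\leq C(1+|y|^2)^{-3/2}|v|$. So $F$ extends to a continuous family of seminorms on the tangent planes of $S^2=\R^2\cup\{\infty\}$, vanishing at $\infty$.

Fix $\epsilon>0$. By Appendix~\ref{apx:B} there is a smooth metric $\gamma$ on $S^2$ with
\[
 F\leq|\cdot|_\gamma,\qquad \Area(\gamma)\leq2\int\kappa\,dy+\epsilon\leq4\crs(B)+\epsilon .
\]
Let $f$ be the Morse function given by Theorem~\ref{th:slicing} for $\gamma$.

\medskip\noindent\emph{Step 2: the sweepout.} For large $k$ consider the steep graphs
\[
 u_t(y)=(y,\,t+kf(y)),\qquad t\in\R .
\]
They extend to maps $S^2\to S^3=\R^3\cup\{\infty\}$ that are jointly smooth in $y$ and $t$. Indeed, in the coordinate $w=y/|y|^2$, the inversion of $\R^3$ takes $u_t$ to
\[
 \frac{(w,\,z|w|^2)}{1+z^2|w|^2},\qquad z=t+kf .
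\]
As $t\to\pm\infty$, the maps $u_t$ converge uniformly to the point $\infty$. Their Dirichlet integrals $\int\Omega(u_t)^2(2+k^2|\nabla f|^2)\,dy$ tend to zero by dominated convergence. Finally, $(y,t)\mapsto u_t(y)$ is a diffeomorphism of $\R^3$. Hence $(u_t)$, $t\in[-\infty,\infty]$, is a sweepout. Its flux satisfies
\begin{equation}\label{eq:two-terms}
 \Flux(B;u_t)\leq\int_{\R^2}|\hat B_3(u_t(y))|\,dy+k\int_{\R^2}|\langle p(u_t(y)),\nabla f(y)\rangle|\,dy .
\end{equation}

\medskip\noindent\emph{Step 3: the limit $k\to\infty$.} By \eqref{eq:decay}, the first term of \eqref{eq:two-terms} is at most
\[
 C\int_{\{|t+kf|\leq\sqrt k\}}\frac{dy}{(1+|y|^2)^2}+C\int_{\R^2}\frac{dy}{(1+k+|y|^2)^2}.
\]
The first integral is taken over the preimage under $f$ of an interval of length $2/\sqrt k$, and the fibers of $f$ have measure zero. So both integrals tend to zero, uniformly in $t$.

By the coarea formula, the second term of \eqref{eq:two-terms} equals
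\[
 \int_\R\ell\Bigl(\frac{z-t}k,\,z\Bigr)dz,\qquad\text{where}\quad \ell(s,z)=\int_{f^{-1}(s)}|p(y,z)\times dy| .
\]
The fibers of $f$ have bounded spherical length, so \eqref{eq:decay} gives $\ell(s,z)\leq C(1+z^2)^{-1}$. The function $\ell$ is continuous. Indeed, its integrand extends continuously to $TS^2\times\R$, the fibers vary smoothly away from the critical points, and they have length $O(r)$ in an $r$-disk about a critical point. Also $\ell$ vanishes for $s$ outside a compact interval, so it is uniformly continuous on every strip $|z|\leq z_0$. Consequently, uniformly in $t$,
\[
 \int_\R\ell\Bigl(\frac{z-t}k,z\Bigr)dz=\int_\R\ell\Bigl(-\frac tk,z\Bigr)dz+o(1)=\int_{f^{-1}(-t/k)}F+o(1).
\]
The last integral is at most the $\gamma$-length of a fiber. Thus $\W(B)\leq52\sqrt{4\crs(B)+\epsilon}$, and $\epsilon$ was arbitrary.
\end{proof}

\section{Energy bound.}\label{sec:energy}

Freedman and He \cite{FH} observed that the Hardy--Littlewood--Sobolev inequality, with Lieb's constant \cite{Li}, controls the crossing number. With \eqref{eq:decay} it reads
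\begin{equation}\label{eq:HLS}
 \crs(B)\leq\frac1{4\pi}\iint\frac{|\hat B(x)|\,|\hat B(x')|}{|x-x'|^2}\,dx\,dx'\leq\Bigl(\frac\pi{16}\Bigr)^{1/3}\|B\|^2_{L^{3/2}}\leq\|B\|^2_{L^{3/2}} .
\end{equation}

\begin{theorem}[Energy bound]\label{th:energy}
Let $B$ be a smooth divergence free field on $S^3$ and let $\varphi$ be any diffeomorphism. Then
\[
 \|\varphi\cdot B\|_{L^{3/2}}\geq\sqrt{\crs(\varphi\cdot B)}\geq\frac{\W(B)}{104}.
\]
If $B$ has no zeros, the right hand side is at least $10^{-4}q(B)$, and
\[
 E_2(\varphi\cdot B)\geq10^{-9}q(B)^2>0 .
\]
In particular, $B$ does not relax.
\end{theorem}

\begin{proof}
Apply \eqref{eq:HLS} and Theorem~\ref{th:crossing} to $\varphi\cdot B$, and use \eqref{eq:invariance}. If $B$ has no zeros, Theorem~\ref{th:positive} gives $\W(B)/104\geq q(B)/7280$. The last claim follows from H\"older's inequality $\|\cdot\|_{L^{3/2}}^2\leq(2\pi^2)^{1/3}\|\cdot\|_{L^2}^2$.
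\end{proof}

The bound involves only the initial field, and it is uniform on a $C^1$-neighborhood of that field. It holds for all time along every smooth solution of ideal MHD, compressible or not. Next we turn to other manifolds. Recall that $M$ is \emph{aspherical} if its universal cover is contractible.

\begin{theorem}\label{th:general}
Let $M$ be either a closed connected oriented Riemannian 3-manifold that is not aspherical, or a compact Riemannian solid torus. Let $B$ be a smooth divergence free field on $M$, without zeros and tangent to $\partial M$. Then $\inf_\varphi\|\varphi\cdot B\|_{L^{3/2}}>0$, where $\varphi$ ranges over all diffeomorphisms of $M$.
\end{theorem}

\begin{proof}
If $M$ is closed, $\pi_1(M)$ is infinite and $\pi_2(M)=0$, then $M$ is aspherical by the Hurewicz theorem. This leaves three cases.

\emph{(i) $M$ is closed and $\pi_1(M)$ is finite.} By the Poincar\'e conjecture \cite{MT}, the universal cover is diffeomorphic to $S^3$. Both $\omega_B$ and $\varphi$ lift to it. Replacing the lifted metric by the round one changes the $L^{3/2}$-norm of a 2-form by a bounded factor. So Theorem~\ref{th:energy} applies.

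\emph{(ii) $M$ is closed and $\pi_2(M)\neq0$.} Call a Lipschitz map $S^2\to M$ \emph{essential} if it is not null-homotopic. For each smooth metric there is a conformal harmonic map of least area among the essential ones \cite{SU,MY}. Apply this to $g_\delta$, use Theorem~\ref{th:gap} and \eqref{eq:collapse}, and let $\delta\to0$. We get
\begin{equation}\label{eq:essential}
 \Flux(B;u)\geq\frac1{31\Lambda^2}\qquad\text{for every essential }u .
\end{equation}
By the sphere theorem, $M$ contains an embedded $S^2\times[0,1]$ with essential slices. By Fubini's theorem some slice $S$ has $\Flux(\varphi\cdot B;S)\leq C\|\varphi\cdot B\|_{L^1}$, with $C$ independent of $\varphi$. Applying \eqref{eq:essential} to $\varphi^{-1}(S)$ bounds the $L^1$-norm from below, and hence also the $L^{3/2}$-norm.

\emph{(iii) $M$ is a solid torus.} Its double is $S^2\times S^1$, with a reflection $\rho$. In a collar of $\partial M$ write $\omega_B=ds\wedge\eta_s+\xi_s$, where $\eta_s$ and $\xi_s$ are forms on $\partial M$. Tangency means that $\xi_0=0$. So extending $\omega_B$ by $-\rho^*\omega_B$ gives a closed Lipschitz 2-form $\bar\omega$ on the double, without zeros.

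De Rham regularization \cite{dR} gives smooth closed forms that converge uniformly to $\bar\omega$ and have bounded $C^1$-norms. For them \eqref{eq:Lambda-B} is eventually bounded, so \eqref{eq:essential} holds for $\bar\omega$ with some finite $\Lambda$. A meridian disk of $M$ doubles to an essential sphere with twice the unsigned flux. Hence all meridian disks have unsigned flux bounded below. We conclude as in (ii), using a fixed foliation of $M$ by meridian disks.
\end{proof}

\section{Fields which relax.}\label{sec:relax}

Theorem~\ref{th:general} needs an assumption on $M$, because of a classical example. Let $M$ be a compact quotient $\Gamma\backslash\widetilde{SL}_2(\R)$. It carries volume preserving fields $X$ and $Y$ without zeros, generating the geodesic and horocycle flows, with $[X,Y]=Y$. The flow of $X$ takes $Y$ to $e^{-t}Y$, so $Y$ relaxes. Such quotients include homology spheres, for instance $\Sigma(2,3,7)$ \cite{Mi}.

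The absence of zeros is needed as well. The rotation field relaxes, but it vanishes along a whole line. We show that a single point is enough.

\begin{theorem}[One null point]\label{th:one-zero}
There is a smooth divergence free field $B$ on $S^3$ with exactly one zero, and a sequence $\varphi_m\in\SDiff_0(S^3)$, such that $(\varphi_m)_*B\to0$ in $C^\infty$.
\end{theorem}

We combine the approximation by conjugation of Anosov and Katok \cite{AnK} with a twist that is later undone, as in Wilson's plug \cite{Wi}. Let $U=S^3\setminus\{o\}$ for a point $o$. In cylindrical coordinates $(r,\theta,z)$, let $\mathcal C=\{r<1,\ 0<z<L\}\subset\R^3$, where $\pi L=\vol(S^3)$.

A \emph{chart} is a diffeomorphism $\Psi:\mathcal C\to U$ that preserves the volume form. Charts exist by the theorem of Greene and Shiohama \cite{GS}: two positive volume forms on $\R^d$, $d\geq2$, with the same finite total volume are diffeomorphic. A \emph{profile} is a smooth function $G(r,z)$ with compact support in the rectangle $(0,1)\times(0,L)$. A chart and a profile define two divergence free fields on $S^3$, compactly supported in $U$:
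\[
 Y=\Psi_*(G\,\partial_\theta),\qquad R=\Psi_*\bigl((\partial_zG)\,\partial_\theta\bigr).
\]

\begin{lemma}\label{lem:chart}
For every chart $\Psi$ and compact set $K\subset U$ there are a chart $\Psi'$ and a profile $G'$ whose field $R'$ equals $\Psi_*\partial_z$ near $K$.
\end{lemma}

\begin{proof}
Put $\tau=2\pi/L$. The rectangle $(0,1)\times(0,L)$ has area $\pi$ for the form $\tau r\,dr\wedge dz$. So there is an area preserving diffeomorphism $\beta$ from the open unit disk onto it, with either orientation. Let $j:\mathcal C\to\mathcal C$ send $(x_1,x_2,z)$ to the point with angle $\tau z$ and with $(r,z)$-coordinates $\beta(x_1,x_2)$. For the right orientation of $\beta$, the map $j$ is an embedding that preserves the volume form, and $j_*\partial_z=\tau\partial_\theta$.

Take a smooth closed ball $D\subset\mathcal C$ containing $\Psi^{-1}(K)$ in its interior. By the disk theorem, $j$ agrees near $D$ with a compactly supported diffeomorphism $j_0$ of $\mathcal C$. The form $j_0^*\vol-\vol$ has compact support in the connected open set $\mathcal C\setminus D$, and its integral is zero. By Moser's argument \cite{Mo}, we can correct $j_0$ there to a volume preserving diffeomorphism $j_1$ of $\mathcal C$ that still agrees with $j$ near $D$.

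Put $\Psi'=\Psi\circ j_1^{-1}$. Then $\Psi'_*(\tau\partial_\theta)=\Psi_*\partial_z$ near $K$. Take for $G'$ any profile that equals $\tau z$ near the projection of $j(D)$ to the rectangle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:one-zero}]
Start from any chart $\Psi_1$ and profile $G_1$. Lemma~\ref{lem:chart} gives inductively charts $\Psi_i$, profiles $G_i$ and compact sets $K_1\subset K_2\subset\dots$ with union $U$, such that
\[
 \operatorname{supp}Y_i\subset K_i,\qquad R_{i+1}=(\Psi_i)_*\partial_z\ \text{ near }K_i .
\]
In the chart $\Psi_i$, the flow $h_i^t$ of $Y_i$ is $(r,\theta,z)\mapsto(r,\theta+tG_i(r,z),z)$. Hence
\begin{equation}\label{eq:twist}
 (h_i^t)_*R_{i+1}=R_{i+1}+tR_i\qquad\text{on }S^3 .
\end{equation}
For positive numbers $\epsilon_1,\epsilon_2,\dots$ to be chosen, put
\[
 H_0=\mathrm{id},\qquad H_i=H_{i-1}\circ h_i^{\epsilon_i/\epsilon_{i+1}},\qquad B_i=(H_{i-1})_*(\epsilon_iR_i).
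\]
By \eqref{eq:twist},
\[
 B_{i+1}-B_i=\epsilon_{i+1}(H_{i-1})_*R_{i+1}.
\]
The diffeomorphism $H_i\in\SDiff_0(S^3)$ is supported in $K_i$, and $R_{i+1}$ has no zeros on $K_i$. So $b_i=\min_{K_i}|B_{i+1}|$ is positive.

The maps $H_0,\dots,H_{i-1}$ and the numbers $b_1,\dots,b_{i-1}$ depend only on $\epsilon_1,\dots,\epsilon_i$. We may therefore take $\epsilon_1=1$ and choose each $\epsilon_{i+1}$ so small that
\begin{itemize}
\item[(a)] $\|\epsilon_{i+1}(H_m^{-1}\circ H_{i-1})_*R_{i+1}\|_{C^i}\leq2^{-i}$ for $0\leq m\leq i-1$,
\item[(b)] $\sup|B_{i+1}-B_i|\leq2^{-i}b_m$ for $1\leq m\leq i-1$.
\end{itemize}
By (a) with $m=0$, the fields $B_i$ converge in $C^\infty$ to a divergence free field $B$. Every $B_i$ vanishes at $o$, so $B(o)=0$. By (b), $|B|\geq b_m/2$ on $K_m$, so $B$ has no other zero. Finally, for $m\geq1$,
\[
 (H_m^{-1})_*B=\epsilon_{m+1}R_{m+1}+\sum_{i\geq m+1}\epsilon_{i+1}(H_m^{-1}\circ H_{i-1})_*R_{i+1}.
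\]
By (a), this has $C^m$-norm at most $2^{1-m}$. Take $\varphi_m=H_m^{-1}$.
\end{proof}

\section{Comparison to the known approaches.}\label{sec:compare}

Arnold's bound \cite{Ar} is empty when the helicity vanishes, and this does happen for fields without zeros. On $S^3\subset\mathbb C^2$ let $\theta_j=\arg z_j$ and
\[
 B=\partial_{\theta_1}+(1-3|z_1|^2)\,\partial_{\theta_2}.
\]
The function $|z_1|^2$ is uniformly distributed on $[0,1]$. Two orbits on its level tori $s<t$ have asymptotic linking number proportional to $1-3s$. The helicity is thus a multiple of $\int_0^1(1-s)(1-3s)\,ds=0$. Theorem~\ref{th:energy} gives one positive bound for this field and for all of its $C^1$-small perturbations, whether or not any invariant torus survives.

The third order helicity of \cite{Ko} is defined on invariant unlinked domains. The constant in its energy bound depends on the geometry of those domains, which changes during the evolution. The quadratic helicity of \cite{Akh} needs no invariant domain, but it vanishes for an ergodic field with zero helicity. The flux width is defined for all fields, and the constant relating it to the energy is universal. It is a min-max value rather than an integral, so it does not conflict with \cite{EPT,Ku}. It does not give the sequence of helicities asked for in \cite{KMS}. For fields without zeros on $S^3$, however, this one invariant always gives the positive energy bound which that sequence was meant to provide.

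The inequality \eqref{eq:HLS} of Freedman and He holds for every field. To our knowledge, $\inf_\varphi\crs(\varphi\cdot B)$ was known to be positive only in the presence of nonzero asymptotic linking, or of knotted or linked invariant sets. By Theorem~\ref{th:energy} it is positive for every field without zeros. Theorem~\ref{th:crossing} is modeled on Guth's width--volume inequality \cite{Gu}. Slicing theorems were applied to Finsler spheres in \cite{ABT}.

The trunkenness of Dehornoy and Rechtman \cite{DR} is the same min-max as $\W$, taken over the level spheres of height functions. These form sweepouts, so the trunkenness is at least $\W(B)$. By Theorem~\ref{th:positive} it is therefore positive for every volume preserving field without zeros. Allowing non-embedded spheres is what lets us use harmonic maps.

Two natural cases remain open. The zero in Theorem~\ref{th:one-zero} is flat, and we do not know whether a field on $S^3$ with only nondegenerate zeros can relax. We also do not know which aspherical manifolds carry a relaxing field without zeros, not even whether $T^3$ does.

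\section*{Appendices}
\appendix

\section{The conformal change}\label{apx:A}

We justify \eqref{eq:Lambda-B}. Let $e_1,e_2,e_3$ be a $g_0$-orthonormal frame, and choose $K_0$ with $|\nabla e_c|\leq K_0|c|$. On the unit sphere a left invariant frame has $\nabla_ve_c=\pm v\times e_c$, so $K_0=1$.

Write $b=|B|$ and $g=e^{2\psi}g_0$, where $\psi=\frac12\log b$. Then $|\nabla\psi|\leq|\nabla B|/(2b)$. The usual formula for a conformal change of the connection gives, for any field $Y$,
\[
 \nabla^g_v(e^{-\psi}Y)=e^{-\psi}\bigl(\nabla_vY+Y\times(v\times\nabla\psi)\bigr),
\]
where the right hand side refers to $g_0$. The operator norm of an endomorphism is the same for $g$ and $g_0$. Take $Y=B/b$, for which $|\nabla Y|\leq|\nabla B|/b$, and then $Y=e_c$. With $E_i=e^{-\psi}e_i$ we obtain
\[
 |\nabla^gn|\leq\frac{3|\nabla B|}{2b^{3/2}},\qquad
 |\nabla^gE_c|\leq\frac{K_0b+\frac12|\nabla B|}{b^{3/2}}\,|c| .
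\]
So \eqref{eq:Lambda} holds with the constant \eqref{eq:Lambda-B}.

\section{A Riemannian majorant for \texorpdfstring{$F$}{F}}\label{apx:B}

We construct the metric $\gamma$ used in Section~\ref{sec:crossing}. For $\eta\geq0$ let $F^\eta=F+\eta|\cdot|_0$, where $|\cdot|_0$ is the round norm on $S^2$. Then $F^\eta_y$ is the support function of a symmetric compact convex set $Q^\eta_y\subset T_y^*S^2$, which depends continuously on $(y,\eta)$. Consider the density
\[
 \Delta^\eta(y)=\max\{|\alpha\wedge\beta|:\alpha,\beta\in Q^\eta_y\}.
\]
It converges uniformly to $\Delta^0$ as $\eta\to0$. The set $Q^0_y$ consists of the covectors
\[
 v\longmapsto\int\phi(z)\,\bigl(p(y,z)\times v\bigr)\,dz,\qquad|\phi|\leq1 .
\]
Hence $\Delta^0\leq\kappa\,dy$.

Let $\eta>0$ and let $\alpha,\beta$ realize $\Delta^\eta(y)$. By Cramer's rule, every element of $Q^\eta_y$ is a combination of $\alpha$ and $\beta$ with coefficients in $[-1,1]$. Therefore $(F^\eta_y)^2\leq2(\alpha^2+\beta^2)$. The quadratic form on the right has area density $2\Delta^\eta(y)$.

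Among all quadratic forms that dominate $(F^\eta_y)^2$, take the one with the least area density. It corresponds to the L\"owner ellipse of $Q^\eta_y$, so it is unique and depends continuously on $y$. This gives a continuous metric $\gamma^\eta\geq F^2$ of area at most $2\int\Delta^\eta$. Choose a smooth metric $\gamma$ with $\gamma^\eta\leq\gamma\leq(1+\eta)\gamma^\eta$. For small $\eta$ its area is at most $2\int\kappa\,dy+\epsilon$, as required.

\begin{thebibliography}{99}
\small
\bibitem{Akh} P.~M.~Akhmet'ev, \emph{Quadratic helicities and the energy of magnetic fields}, arXiv:1110.0997.
\bibitem{ABT} J.~C.~\'Alvarez Paiva, F.~Balacheff, K.~Tzanev, \emph{Isosystolic inequalities for optical hypersurfaces}, Adv. Math. 301 (2016).
\bibitem{AnK} D.~V.~Anosov, A.~B.~Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).
\bibitem{Ar} V.~I.~Arnold, \emph{The asymptotic Hopf invariant and its applications}, Selecta Math. Soviet. 5 (1986).
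\bibitem{AK} V.~I.~Arnold, B.~A.~Khesin, \emph{Topological methods in hydrodynamics}, Springer, 1998.
\bibitem{BS} F.~Balacheff, S.~Sabourau, \emph{Diastolic and isoperimetric inequalities on surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).
\bibitem{Be} M.~A.~Berger, \emph{Third-order link integrals}, J. Phys. A 23 (1990).
\bibitem{CM} T.~H.~Colding, W.~P.~Minicozzi II, \emph{Width and finite extinction time of Ricci flow}, Geom. Topol. 12 (2008); arXiv:0707.0108.
\bibitem{DR} P.~Dehornoy, A.~Rechtman, \emph{The trunkenness of a volume-preserving vector field}, Nonlinearity 30 (2017); arXiv:1606.01639.
\bibitem{dR} G.~de Rham, \emph{Differentiable manifolds}, Springer, 1984.
\bibitem{EPT} A.~Enciso, D.~Peralta-Salas, F.~Torres de Lizaur, \emph{Helicity is the only integral invariant of volume-preserving transformations}, Proc. Natl. Acad. Sci. USA 113 (2016).
\bibitem{Fr88} M.~H.~Freedman, \emph{A note on topology and magnetic energy in incompressible perfectly conducting fluids}, J. Fluid Mech. 194 (1988).
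\bibitem{Fr99} M.~H.~Freedman, \emph{Zeldovich's neutron star and the prediction of magnetic froth}, in: The Arnoldfest, Fields Inst. Commun. 24, 1999.
\bibitem{FH} M.~H.~Freedman, Z.-X.~He, \emph{Divergence-free fields: energy and asymptotic crossing number}, Ann. of Math. 134 (1991).
\bibitem{GS} R.~E.~Greene, K.~Shiohama, \emph{Diffeomorphisms and volume-preserving embeddings of noncompact manifolds}, Trans. Amer. Math. Soc. 255 (1979).
\bibitem{GOR} R.~Gulliver, R.~Osserman, H.~Royden, \emph{A theory of branched immersions of surfaces}, Amer. J. Math. 95 (1973).
\bibitem{Gu} L.~Guth, \emph{The width-volume inequality}, Geom. Funct. Anal. 17 (2007).
\bibitem{Ha} J.~Hass, \emph{Minimal surfaces in foliated manifolds}, Comment. Math. Helv. 61 (1986).
\bibitem{KMS} B.~Khesin, G.~Misio{\l}ek, A.~Shnirelman, \emph{Geometric hydrodynamics in open problems}, arXiv:2205.01143.
\bibitem{Ko} R.~Komendarczyk, \emph{The third order helicity of magnetic fields via link maps}, Comm. Math. Phys. 292 (2009); arXiv:0808.1533.
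\bibitem{Ku} E.~A.~Kudryavtseva, \emph{Helicity is the only invariant of incompressible flows whose derivative is continuous in the $C^1$ topology}, Math. Notes 99 (2016).
\bibitem{LS} P.~Laurence, E.~Stredulinsky, \emph{Asymptotic Massey products, induced currents and Borromean torus links}, J. Math. Phys. 41 (2000).
\bibitem{Li} E.~H.~Lieb, \emph{Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities}, Ann. of Math. 118 (1983).
\bibitem{Lio} Y.~Liokumovich, \emph{Slicing a 2-sphere}, J. Topol. Anal. 6 (2014); arXiv:1401.0060.
\bibitem{MY} W.~H.~Meeks III, S.-T.~Yau, \emph{Topology of three dimensional manifolds and the embedding problems in minimal surface theory}, Ann. of Math. 112 (1980).
\bibitem{Me} S.~A.~Melikhov, \emph{Satellites and invariants of links}, arXiv:2609.33309.
\bibitem{Mi} J.~Milnor, \emph{On the 3-dimensional Brieskorn manifolds $M(p,q,r)$}, in: Knots, groups, and 3-manifolds, Ann. of Math. Studies 84, 1975.
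\bibitem{MT} J.~Morgan, G.~Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Amer. Math. Soc., 2007.
\bibitem{Mo} J.~Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965).
\bibitem{No} S.~P.~Novikov, \emph{Topology of foliations}, Trans. Moscow Math. Soc. 14 (1965).
\bibitem{SU} J.~Sacks, K.~Uhlenbeck, \emph{The existence of minimal immersions of 2-spheres}, Ann. of Math. 113 (1981).
\bibitem{Su} D.~Sullivan, \emph{A homological characterization of foliations consisting of minimal surfaces}, Comment. Math. Helv. 54 (1979).
\bibitem{Wi} F.~W.~Wilson, \emph{On the minimal sets of non-singular vector fields}, Ann. of Math. 84 (1966).
\end{thebibliography}

\end{document}
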